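\documentclass[11pt]{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\DeclareMathOperator{\inn}{Inn}
\DeclareMathOperator{\mlt}{Mlt}
\DeclareMathOperator{\nuc}{Nuc}

\def\cl#1{\mathit{c\ell}(#1)}

\title[Loops with commuting inner mappings]{The structure and the orders of loops with commuting inner mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how far a loop with commuting inner mappings can be from having
nilpotency class two. Such a loop has class at most three, and the third term
of its lower central series has exponent dividing six. Class three occurs in
order $m$ if and only if $2^7$ or $3^{15}$ divides $m$, and among Moufang loops
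if and only if $2^{11}$ divides $m$. The AIM conjecture is false, and its
smallest counterexamples have order $2^{15}$.
\end{abstract}

\maketitle

\section{Introduction}

The inner automorphisms of a group commute exactly when the group is nilpotent
of class at most two. Bruck \cite{BruckTAMS} showed that half of this statement
survives in loops: if $\cl{Q}\le 2$ then the inner mapping group $\inn Q$ is
abelian. Loops with abelian inner mapping group are known as \emph{AIM loops}.
Finite AIM loops are nilpotent by a theorem of Niemenmaa and Kepka \cite{NiKe},
but Cs\"org\H{o} \cite{Csorgo} found one of order $128$ and class three. An AIM
loop that does not satisfy $\cl{Q}\le 2$ is said to be of \emph{Cs\"org\H{o}
type}.

Which orders can a loop of Cs\"org\H{o} type have? Dr\'apal and
Vojt\v{e}chovsk\'y obtained many examples of order $128$ from trilinear forms.
They asked whether the class can exceed three, whether the order can be less
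than $128$, and whether it can be odd \cite[Problem 7.1]{DrVo}. Later they
proved that their method gives neither a smaller example nor an odd one
\cite{DrVo2}. Nagy and Vojt\v{e}chovsk\'y \cite{NaVo} showed that a
\emph{Moufang} AIM loop has class at most two if it has odd order or is
uniquely $6$-divisible, and they constructed a Moufang loop of Cs\"org\H{o}
type of order $2^{14}$. Kinyon, Veroff and Vojt\v{e}chovsk\'y \cite{KVV}
reported computer proofs of the same bound on the class for all uniquely
$2$-divisible Moufang and left Bol AIM loops.

What does a general AIM loop look like? The paper \cite{KVV} states Kinyon's
\emph{AIM conjecture}: if $Q$ is an AIM loop with center $Z(Q)$ and nucleus
$\nuc(Q)$, then
\begin{equation}\label{eq:aim}
    Q/Z(Q)\text{ is a group and }Q/\nuc(Q)\text{ is an abelian group.}
\end{equation}
The conjecture has been the goal of a long project in automated deduction
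\cite{KVV,Veroff}, which has confirmed it in many varieties of loops. It implies
$\cl{Q}\le 3$. A proof of this weaker statement, combining automated deduction
with a higher-level argument, was announced by Kinyon, Veroff and
Vojt\v{e}chovsk\'y \cite{Kinyon}.

In this paper we drop the Moufang law from the theorem of Nagy and
Vojt\v{e}chovsk\'y and find the exact condition on the order. We prove:
\begin{enumerate}
\item[$\bullet$] In every AIM loop, finite or not, the third term of the lower
central series is a central subgroup of exponent dividing $6$ (Theorem
\ref{th:main}). For free AIM loops of finite rank we determine this subgroup
(Corollary \ref{cr:free}).
\item[$\bullet$] A loop of Cs\"org\H{o} type of order $m$ exists if and only if
$2^7$ or $3^{15}$ divides $m$. A Moufang one exists if and only if $2^{11}$
divides $m$ (Theorem \ref{th:orders}).
\item[$\bullet$] The AIM conjecture is false. A counterexample of order $m$
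exists if and only if $2^{15}$ or $3^{15}$ divides $m$ (Theorem
\ref{th:orders}).
\end{enumerate}
The bound $\cl{Q}\le 3$ contained in the first statement is the result
announced in \cite{Kinyon}. We prove it by hand, and nothing below depends on a
computer calculation.

We work inside the multiplication group and exploit intersections of point
stabilizers, an idea from the theory of connected transversals \cite{NiKe}. As
in \cite{NaVo}, torsion arises because an iterated commutator is symmetric for
one reason and alternating for another. The main new step is to obtain the
necessary linearity without assuming any loop identity. Our examples are built
on exterior algebras, like the loops of Bruck used in \cite{NaVo}. They can be
verified independently of Sections \ref{sc:fg}--\ref{sc:moufang}.

\section{Prerequisites}

\subsection{Notation}

Our general reference is \cite{Bruck}. Permutations act on the right. For a loop
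$Q$, let $yL_x=xy$ and $yR_x=yx$. We write $G=\mlt Q$ for the group generated by
these translations, $G_x$ for the stabilizer of $x\in Q$, and $H=\inn Q=G_1$.
The group $H$ is generated by the mappings
\begin{displaymath}
    T(x)=R_xL_x^{-1},\quad L(x,y)=L_xL_yL_{yx}^{-1},\quad R(x,y)=R_xR_yR_{xy}^{-1},
\end{displaymath}
so AIM loops form a variety. Note that $L_xR_yL_x^{-1}R_y^{-1}\in H$, too. In an
AIM loop every $G_x$ is abelian, being conjugate to $H$.

Commutators and associators are defined by $xy=(yx)[x,y]$ and
$(xy)z=(x(yz))[x,y,z]$. The \emph{nucleus} $\nuc(Q)$ consists of the elements
that associate, in every position, with all elements of $Q$. The \emph{center}
$Z(Q)$ is the set of fixed points of $H$. For $b\in Q$ and $h\in H$ we define
$(b\mid h)\in Q$ by
\begin{displaymath}
    bh=b\cdot(b\mid h).
\end{displaymath}

\subsection{Central series}

Let $Z_2(Q)/Z(Q)=Z(Q/Z(Q))$. If $b\in Z_2(Q)$ then every $(b\mid h)$ is central,
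and
\begin{equation}\label{eq:TR}
    (b\mid T(x))=[b,x],\qquad (b\mid R(x,y))=[b,x,y].
\end{equation}
The \emph{lower central series} starts with $\gamma_1(Q)=Q$, and
$\gamma_{i+1}(Q)$ is the least normal subloop modulo which $\gamma_i(Q)$ is
central. Thus $\gamma_2(Q)$ is the derived subloop $Q'$, and $\cl{Q}\le i$ means
that $\gamma_{i+1}(Q)=1$. If $\gamma_{i+1}(Q)$ is central, it is the subgroup
generated by all $(b\mid h)$ with $b\in\gamma_i(Q)$ and $h\in H$.

Loops of class at most $i$ form a variety. In a finite nilpotent loop the order
of a subloop divides the order of the loop, by induction on the class.

\subsection{Normal subloops and the multiplication group}\label{ss:normal}

The $G$-invariant partitions of $Q$ are precisely the partitions into cosets of
normal subloops. In particular, the orbits of a normal subgroup of $G$ are the
cosets of a normal subloop.

For $K\unlhd Q$, the natural epimorphism $G\to\mlt(Q/K)$ maps $H$ onto
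$\inn(Q/K)$. We denote its kernel by $G(K)$. It contains $L_xL_y^{-1}$ and
$R_xR_y^{-1}$ whenever $xK=yK$, and its orbits are the cosets of $K$.

If $G_x\le C\le G$, then $C$ is the stabilizer of a block containing $x$, that
is, of a coset $xK$ with $K\unlhd Q$. The core of $C$ is then $G(K)$. Hence $K$
depends on $C$ only, and not on $x$.

Translations by central elements lie in the center of $G$. Therefore, if $K\le
Z(Q)$, every element of $G(K)$ has the form $x\mapsto x\cdot t(xK)$ for a unique
function $t:Q/K\to K$, and composition corresponds to the pointwise product of
functions.

\subsection{Alternating mappings}

Let $V$, $Z$ be abelian groups. A mapping $F:V^n\to Z$ is \emph{linear} if it is
a homomorphism in each variable. A linear mapping is \emph{alternating} if it
vanishes whenever two arguments are equal.

\begin{lemma}\label{lm:alt}
Let $F:V^n\to Z$.
\begin{enumerate}
\item[(i)] Join $i$ to $j$ if $F$ vanishes whenever $x_i=x_j$. If $F$ is linear
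and this graph on $\{1,\dots,n\}$ is connected, then $F$ is alternating.
\item[(ii)] If $F$ changes sign under the transposition $(i\,j)$ and is invariant
under $(j\,k)$, then $2F=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i), $F$ changes sign under the transpositions given by the edges. These
generate the symmetric group, so any pair of positions can be moved to an edge.
Part (ii) follows from $(i\,j)(j\,k)(i\,j)=(j\,k)(i\,j)(j\,k)$.
\end{proof}

\section{Finitely generated loops with commuting inner mappings}\label{sc:fg}

For $x\in Q$, let $K_x$ be the least normal subloop of $Q$ modulo which $x$ is
central.

\begin{lemma}\label{lm:Kx}
Let $Q$ be an AIM loop and $x\in Q$. Then $G(K_x)$ is abelian. Moreover, $K_x$
is an abelian group on which $H$ acts by automorphisms and $H\cap G(K_x)$ acts
trivially.
\end{lemma}
\begin{proof}
Suppose that $h\in H$ fixes $x$. The centralizer $C$ of $h$ in $G$ contains both
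$G_1$ and $G_x$. By \S\ref{ss:normal}, there is a normal subloop $K$ such that
$C$ is the stabilizer of $K$ and also the stabilizer of $xK$. As $H\le C$, the
coset $xK$ is central in $Q/K$. Thus $K_x\le K$ and $G(K_x)\le G(K)\le C$. We
have shown that $H\cap G_x$ centralizes $G(K_x)$.

For $y\in Q$, the mappings
\begin{displaymath}
    L_yR_xL_{yx}^{-1}\quad\text{and}\quad R_yL_xR_{xy}^{-1}
\end{displaymath}
fix both $1$ and $x$, and they belong to $G(K_x)$. So they lie in the center of
$G(K_x)$, and so does the normal subgroup $B$ of $G$ that they generate. The
orbits of $B$ are the cosets of a normal subloop, modulo which
\begin{displaymath}
    (yz)x=(yx)z,\qquad x(zy)=z(xy)
\end{displaymath}
hold for all $y$, $z$. In this quotient $x$ commutes with everything (take
$y=1$), and
\begin{displaymath}
    (xy)z=(yx)z=(yz)x=x(yz)=y(xz)=y(zx),
\end{displaymath}
so $x$ is central there. Hence $B$ is transitive on $K_x$. It follows that
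$G(K_x)=(H\cap G(K_x))B$, a product of an abelian subgroup and a central
subgroup. So $G(K_x)$ is abelian.

For $b\in K_x$ and $\mu\in G(K_x)$ we now have $b\mu=1L_b\mu=1\mu L_b=b(1\mu)$.
Thus $\mu\mapsto 1\mu$ is a homomorphism of $G(K_x)$ onto $K_x$, and $b\mu=b$ if
$\mu\in H$. Finally, $H$ acts by automorphisms because
$(1\mu)h=1(h^{-1}\mu h)$.
\end{proof}

\begin{proposition}\label{pr:fg}
An AIM loop generated by $n$ elements is nilpotent of class at most $n+1$.
\end{proposition}
\begin{proof}
Let $Q=\langle x_1,\dots,x_n\rangle$ and $A=G(K_{x_1})\cdots G(K_{x_n})$. By
Lemma \ref{lm:Kx} and Fitting's theorem, $A$ is a normal subgroup of $G$ of
nilpotency class at most $n$.

Let $K$ be the join of the normal subloops $K_{x_i}$. Then $Q/K$ is generated by
central elements, so it is an abelian group. The cosets $L_yA$ and $R_yA$ do not
change when $y$ is changed modulo some $K_{x_i}$, so they depend only on $yK$.
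Since $x_i$ is central modulo $K_{x_i}$, we have
\begin{displaymath}
    L_{yx_i}A=L_yL_{x_i}A,\quad R_{yx_i}A=R_yR_{x_i}A,\quad L_{x_i}A=R_{x_i}A.
\end{displaymath}
Hence $yK\mapsto L_yA$ and $yK\mapsto R_yA$ are one and the same homomorphism
from the abelian group $Q/K$ to $G/A$. All generators of $H$ are therefore
trivial modulo $A$, that is, $H\le A$.

It remains to see that $\cl{Q}\le n+1$ whenever $H$ lies in a normal subgroup
$A$ of $G$ of class at most $n$. This is clear for $n=0$. In general, $H$ fixes
the orbit $1Z(A)$ pointwise, so $Z(A)\le G(Z(Q))$. The image of $A$ in
$\mlt(Q/Z(Q))$ thus has class at most $n-1$, and induction applies.
\end{proof}

\section{Loops of class three with commuting inner mappings}\label{sc:three}

Throughout the rest of the paper we put
\begin{gather*}
    s(x,y,z)=[[x,y],z],\qquad g(x,y,z,u)=[[x,y,z],u],\\
    f(x,y,z,u,v)=[[x,y,z],u,v].
\end{gather*}
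The goal of this section is the following result, in which $\gamma_3(Q)$ is
written additively.

\begin{theorem}\label{th:three}
Let $Q$ be an AIM loop with $\cl{Q}\le 3$. Then $s$, $g$, $f$ depend only on the
cosets of their arguments modulo $Q'$, and:
\begin{enumerate}
\item[(i)] $g$ and $f$ are linear and alternating, $6g=3f=0$, and
$[[x,y],z,u]=g(x,y,z,u)$;
\item[(ii)] $s$ is symmetric, it vanishes whenever two arguments are equal,
$2s=0$, and
\begin{displaymath}
    s(xy,z,u)=s(x,z,u)+s(y,z,u)+3g(x,y,z,u);
\end{displaymath}
\item[(iii)] if $X$ generates $Q$, then $\gamma_3(Q)$ is generated by the values
of $s$, $g$, $f$ on $X$;
\item[(iv)] $Q/Z(Q)$ is a group if and only if $g=f=0$, if and only if
$Q'\le\nuc(Q)$.
\end{enumerate}
\end{theorem}

The first lemma makes no assumption on the class.

\begin{lemma}\label{lm:Z2}
Let $Q$ be an AIM loop, $N=G(Q')$ and $K=Q'\cap Z_2(Q)$. Then:
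\begin{enumerate}
\item[(i)] $G(Z(Q))$ centralizes $N$, and $H\cap G(Z(Q))$ fixes $Q'$ pointwise;
\item[(ii)] any $b\in K$ and $c\in Q'$ commute, and they associate in every order
with every $y\in Q$; in particular, $K$ is an abelian group;
\item[(iii)] the equation $1\mu\nu=(1\nu\mu)\cdot\omega(\mu,\nu)$ defines a
mapping $\omega:G(K)\times N\to Z(Q)$ that is a homomorphism in each variable;
\item[(iv)] the mapping $K\times H\to Z(Q)$, $(b,h)\mapsto(b\mid h)$ is a
homomorphism in each variable, and $(cb)h=(ch)(bh)$ for $c\in Q'$, $b\in K$,
$h\in H$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The normal closure of $H$ lies in $N$. Its orbits are the cosets of a normal
subloop whose quotient has trivial inner mapping group, so it is transitive on
$Q'$, and it equals $N$. The group $G(Z(Q))$ is generated by inner mappings and
central translations, so it centralizes $H$. Being normal, it centralizes $N$.
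An inner mapping that centralizes $N$ fixes $1N=Q'$ pointwise.

(ii) The inner mappings $T(b)$, and $L(x,y)$, $R(x,y)$,
$L_xR_yL_x^{-1}R_y^{-1}$ with $b\in\{x,y\}$, lie in $G(Z(Q))$. By (i) they fix
$c$.

(iii) By (i), applied to $Q/Z(Q)$ and to $Q$, we have $[G(K),N]\le N\cap
G(Z(Q))\le Z(N)$. Hence the group commutator $[\mu,\nu]$ is a homomorphism in
each variable on $G(K)\times N$. From $\mu\nu=[\mu,\nu]\nu\mu$ we get
$\omega(\mu,\nu)=1[\mu,\nu]$, and evaluation at $1$ is a homomorphism on
$G(Z(Q))$.

(iv) We have $\omega(\mu,h)=(1\mu\mid h)$ and $1R_bR_{b'}=bb'$, so the first claim
follows from (iii). As $[R_b,h]$ centralizes $N$, it acts on $Q'$ as
multiplication by the central element $1[R_b,h]=(b\mid h)$. Hence
$(cb)h=chR_b[R_b,h]=((ch)b)\cdot(b\mid h)=(ch)(bh)$.
\end{proof}

Until the end of this section, let $Q$ be an AIM loop with $\cl{Q}\le 3$, so that
$K=Q'$ in Lemma \ref{lm:Z2}. Put
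\begin{displaymath}
    Z=Q'\cap Z(Q),\quad P=Q/Z,\quad W=Q'/Z,\quad V=Q/Q',
\end{displaymath}
and write the abelian groups $Z$, $W$, $V$ additively. We have $W=P'\le Z(P)$.

By \S\ref{ss:normal}, the image of $N$ in $\mlt P$ is an additive group $M$ of
functions $V\to W$. It contains the constant functions, which we identify with
the elements of $W$. The image of $H$ is $M_0=\{t\in M;\;t(0)=0\}$. We have
$(\mlt P)/M\cong V$, and conjugation in $\mlt P$ induces on $M$ the shifts
$t\mapsto t^y$, where $t^y(x)=t(x+y)$.

The kernel $G(Z)$ of $N\to M$ is central in $N$, so $\omega$ induces an
alternating linear mapping $M\times M\to Z$. For $w\in W$ and $t\in M$, put
$(w\mid t)=\omega(w,t)$. If $w$, $t$ are the images of $b\in Q'$, $h\in H$, then
$(w\mid t)=(b\mid h)$.

\begin{lemma}\label{lm:pairing}
Let $D\le M$ be generated by all $t^x-t$, where $t\in M$, $x\in V$.
\begin{enumerate}
\item[(i)] If $(w\mid t)=0$ for every $t\in M_0$ then $w=0$.
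\item[(ii)] $(t(x)-t(0)\mid t')=(t'(x)-t'(0)\mid t)$ for all $t$, $t'\in M$ and
$x\in V$.
\item[(iii)] $D\cap M_0=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) holds by the choice of $Z$.

Since $1L_bR_c=bc=1R_cL_b$, the mapping $\omega$ vanishes on pairs of constants.
Let $q\in Q$ represent $x$. The functions $t-t(x)$ and $t'-t'(x)$ fix the point
$qZ$ of $P$. After multiplication by translations from $Z$, their preimages in
$N$ lie in the abelian group $G_q$. So $\omega(t-t(x),t'-t'(x))=0$, that is,
\begin{displaymath}
    \omega(t,t')=(t(x)\mid t')-(t'(x)\mid t).
\end{displaymath}
The left hand side does not depend on $x$, which proves (ii).

Let $d=t^x-t$. Using (ii) at $x+y$ and at $y$, and then for the pair $t$,
$(t')^y$, we get
\begin{displaymath}
    (d(y)\mid t')=(t(x+y)-t(y)\mid t')=(t'(x+y)-t'(y)\mid t)=(d(0)\mid (t')^y).
\end{displaymath}
By additivity, $(d(y)\mid t')=(d(0)\mid (t')^y)$ holds for every $d\in D$. If
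$d(0)=0$, then (i) gives $d(y)=0$ for every $y$.
\end{proof}

The commutator and the associator of $P$ induce mappings $\kappa:V^2\to W$ and
$\alpha:V^3\to W$. Clearly $\kappa(x,x)=0$ and $\kappa(x,y)=-\kappa(y,x)$. The
inner mappings $T(y)$, $R(y,z)$, $L(y,z)$ and $L_yR_zL_y^{-1}R_z^{-1}$ of $P$
are, respectively, the functions
\begin{equation}\label{eq:functions}
    \kappa_y=\kappa(-,y),\quad \alpha_{y,z}=\alpha(-,y,z),\quad
    -\alpha(z,y,-),\quad \alpha(y,-,z).
\end{equation}

\begin{lemma}\label{lm:linear}
The mapping $\alpha$ is linear, $\alpha(x,y,x)=0$, and
\begin{equation}\label{eq:hexagon}
    \kappa(x+y,z)-\kappa(x,z)-\kappa(y,z)=\alpha(x,y,z)+\alpha(y,z,x)+\alpha(z,x,y).
\end{equation}
\end{lemma}
\begin{proof}
We have $D=[M,\mlt P]$, so $(\mlt P)/D$ is a central extension of $M/D$ by the
abelian group $V$. Its commutator induces an alternating linear mapping $V^2\to
M/D$, and by \eqref{eq:functions} this mapping is $(y,z)\mapsto\alpha(y,-,z)+D$.
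The functions $\alpha(y,-,z)$ lie in $M_0$, which embeds in $M/D$ by Lemma
\ref{lm:pairing}(iii). Hence $\alpha$ is linear in its first and third variables,
and it vanishes when they are equal.

The two ways of rebracketing $((xy)z)u$ as $x(y(zu))$ give
\begin{displaymath}
    \alpha(x+y,z,u)+\alpha(x,y,z+u)=\alpha(x,y,z)+\alpha(x,y+z,u)+\alpha(y,z,u),
\end{displaymath}
which now reduces to linearity in the second variable. Finally, passing from
$(xy)z$ to $z(xy)$ through $x(yz)$, $x(zy)$, $(xz)y$, $(zx)y$ gives
\begin{displaymath}
    \kappa(x+y,z)=\alpha(x,y,z)+\kappa(y,z)-\alpha(x,z,y)+\kappa(x,z)+\alpha(z,x,y),
\end{displaymath}
and $-\alpha(x,z,y)=\alpha(y,z,x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:three}]
By Lemma \ref{lm:linear}, $L(y,z)=R(y,z)$ in $P$, so the functions $\kappa_y$ and
$\alpha_{y,z}$ generate $M_0$. By \eqref{eq:TR},
\begin{displaymath}
    s=(\kappa(x,y)\mid\kappa_z),\quad g=(\alpha(x,y,z)\mid\kappa_u),\quad
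    f=(\alpha(x,y,z)\mid\alpha_{u,v}).
\end{displaymath}
Lemma \ref{lm:pairing}(ii) says that
\begin{equation}\label{eq:symmetry}
    (t(x)\mid t')=(t'(x)\mid t)\quad\text{for }t,\,t'\in M_0.
\end{equation}
In particular,
\begin{equation}\label{eq:swaps}
\begin{gathered}
    s(x,y,z)=s(x,z,y),\qquad g(x,y,z,u)=(\kappa(x,u)\mid\alpha_{y,z}),\\
    f(x,y,z,u,v)=f(x,u,v,y,z).
\end{gathered}
\end{equation}
We need two more consequences of \eqref{eq:symmetry}. First, by
\eqref{eq:functions}, $\alpha$ belongs to $M_0$ as a function of any one of its
variables. So $(\alpha(x,y,z)\mid t)=0$ whenever $t\in M_0$ vanishes at $x$, $y$
or $z$. Second, if $J(x,y,z)$ denotes either side of \eqref{eq:hexagon}, then
\begin{equation}\label{eq:J}
    (J(x,y,z)\mid\alpha_{u,v})
    =(\alpha_{u,v}(x+y)-\alpha_{u,v}(x)-\alpha_{u,v}(y)\mid\kappa_z)=0.
\end{equation}

(i) The mapping $f$ is linear. It vanishes if $v\in\{x,y,z\}$, because
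$\alpha_{u,v}(v)=0$. By \eqref{eq:swaps} it then vanishes also if $z=u$. By Lemma
\ref{lm:alt}(i), $f$ is alternating, and \eqref{eq:J} becomes $3f=0$.

The mapping $g$ is linear in $x$, $y$, $z$, and also in $u$ by \eqref{eq:swaps}
and \eqref{eq:J}. It vanishes if $u\in\{x,y,z\}$, because $\kappa_u(u)=0$. So $g$
is alternating, and $[[x,y],z,u]=g(x,z,u,y)=g(x,y,z,u)$.

Since $f$ and $g$ are alternating, so is $\alpha$, by Lemma \ref{lm:pairing}(i).
Thus $J=3\alpha$. But $J$ is symmetric in $x$, $y$, so $6\alpha=0$ and $6g=0$.

(ii) The mapping $s$ vanishes for $x=y$, is antisymmetric in $x$, $y$, and is
symmetric in $y$, $z$. By Lemma \ref{lm:alt}(ii), $2s=0$, so $s$ is symmetric. The
expansion of $s(xy,z,u)$ follows from $J=3\alpha$.

(iii) The group $\gamma_3(Q)$ is generated by all $(w\mid t)$ with $w\in W$, $t\in
M_0$. Since $\alpha$ is linear and $J=3\alpha$, the group $W=P'$ is generated by
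the values of $\kappa$ and $\alpha$ on $X$. For the same reason,
$\kappa_{y+z}=\kappa_y+\kappa_z-3\alpha_{y,z}$, and so
\begin{equation}\label{eq:M0}
    M_0=\langle\kappa_x,\,\alpha_{x,y};\;x,\,y\in X\rangle.
\end{equation}
Pairing these generators gives values of $s$, $g$, $f$ on $X$.

(iv) The loop $Q/Z(Q)$ is a group if and only if $\alpha=0$, which by Lemma
\ref{lm:pairing}(i) is equivalent to $g=f=0$. In that case the mappings $L(x,y)$,
$R(x,y)$, $L_xR_yL_x^{-1}R_y^{-1}$ lie in $G(Z(Q))$, so $Q'\le\nuc(Q)$ by Lemma
\ref{lm:Z2}(i). Conversely, $Q'\le\nuc(Q)$ implies $f=0$ and, by (i), $g=0$.
\end{proof}

\section{Arbitrary loops with commuting inner mappings}

We now show that the hypothesis on the class in Theorem \ref{th:three} is always
satisfied.

\begin{theorem}\label{th:main}
Let $Q$ be an AIM loop. Then $\cl{Q}\le 3$, and $\gamma_3(Q)$ has exponent
dividing $6$. In particular, if $Z(Q)$ has no elements of order $2$ or $3$ then
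$\cl{Q}\le 2$.
\end{theorem}

It suffices to prove that an AIM loop of class at most $4$ has class at most $3$.
Indeed, a finitely generated subloop $S$ of an AIM loop then satisfies
$\gamma_4(S)=\gamma_5(S)$, and it is nilpotent by Proposition \ref{pr:fg}, so
$\cl{S}\le 3$. This is an equational condition, so it holds in the whole loop.
The claim about the exponent then follows from Theorem \ref{th:three}.

Let therefore $Q$ be an AIM loop with $\cl{Q}\le 4$, and put
$\gamma_i=\gamma_i(Q)$. Since $\gamma_3\le Q'\cap Z_2(Q)$, Lemma \ref{lm:Z2} shows
that $\gamma_3$ is an abelian group, which we write additively, and that $(b\mid
h)$ defines a linear mapping $\gamma_3/\gamma_4\times H\to\gamma_4$. The
identities of Theorem \ref{th:three} hold in $Q$ modulo $\gamma_4$. Put
\begin{align*}
    \tau_4&=[s(x_1,x_2,x_3),x_4], & \tau_5&=[g(x_1,\dots,x_4),x_5],\\
    \tau_6&=[f(x_1,\dots,x_5),x_6], & \tau_7&=[f(x_1,\dots,x_5),x_6,x_7].
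\end{align*}

\begin{lemma}\label{lm:four}
Let $Q=\langle X\rangle$ be an AIM loop with $\cl{Q}\le 4$. Then:
\begin{enumerate}
\item[(i)] $((c\mid h)\mid k)=((c\mid k)\mid h)$ for all $c\in Q'$ and $h$, $k\in H$;
\item[(ii)] $\gamma_4$ is generated by the values of $\tau_4,\dots,\tau_7$ on
pairwise distinct elements of $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $b=(c\mid h)$ and $b'=(c\mid k)$; both lie in $\gamma_3$. By Lemma
\ref{lm:Z2}(iv), $chk=(ck)(bk)=((cb')b)\cdot(b\mid k)$, and similarly
$ckh=((cb)b')\cdot(b'\mid h)$. Now $hk=kh$, and $(cb')b=(cb)b'$ by Lemma
\ref{lm:Z2}(ii).

(ii) Let $M_0$ be the group attached to $Q/\gamma_4$ in Section \ref{sc:three}. If
$k\in H$ has trivial image in $M_0$, then $(c\mid k)\in\gamma_4$ for every $c\in
Q'$. By (i), $k$ then fixes every $(c\mid h)$, and hence all of $\gamma_3$. In view
of \eqref{eq:M0} and Theorem \ref{th:three}(iii), $\gamma_4$ is therefore
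generated by the elements
\begin{displaymath}
    (b\mid T(u))=[b,u],\qquad (b\mid R(u,v))=[b,u,v],
\end{displaymath}
where $u$, $v\in X$ and $b$ is a value of $s$, $g$ or $f$ on $X$. All of these are
values of the $\tau_i$ on $X$, because (i) and Theorem \ref{th:three}(i) give
\begin{align*}
    [s(x_1,x_2,x_3),u,v]&=\tau_5(x_1,x_2,u,v,x_3),\\
    [g(x_1,x_2,x_3,x_4),u,v]&=\tau_6(x_1,x_2,x_3,u,v,x_4).
\end{align*}

Suppose that two arguments of $[b,u]$ or $[b,u,v]$ are equal to $x$. If both occur
in $b$, then $b\in\gamma_4$ is central. If $u=v$, then $R(u,v)$ has trivial image
in $M_0$. If one occurs in $b$ and the other outside, then $b\in K_x$, and the
inner mapping in question lies in $G(K_x)$, so it fixes $b$ by Lemma \ref{lm:Kx}.
In all cases the value is trivial.
\end{proof}

Thus, if $\tau_i=0$ in $Q$ for every $i\le n$, then all $n$-generated subloops of
$Q$ have class at most $3$. In particular, this holds for $n=3$. By Theorem
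\ref{th:three}, a $3$-generated subloop $S$ then satisfies $S'\le\nuc(S)$, and a
$2$-generated subloop has class at most $2$.

\begin{lemma}\label{lm:tau4}
Let $Q$ be an AIM loop with $\cl{Q}\le 4$. Then $\tau_4=0$.
\end{lemma}
\begin{proof}
We may assume that $Q$ is free on $x$, $y$, $z$, $u$ in the variety of AIM loops
of class at most $4$, and prove that $\tau_4(x,y,z,u)=0$. By Theorem
\ref{th:three}(ii) and Lemma \ref{lm:four}(i), $\tau_4$ is symmetric and
$2\tau_4=0$. Hence $|\gamma_4|\le 2$ by Lemma \ref{lm:four}(ii). The automorphism
$\theta$ of $Q$ that interchanges $x$, $y$ and fixes $z$, $u$ therefore fixes
$\gamma_4$ pointwise.

Put $c=[x,y]$, $e=(c\mid R(z,u))$, and $\sigma(q)=s(q,z,u)$ for $q\in Q$. We have
$2\sigma(q)=0$ because $\cl{\langle q,z,u\rangle}\le 3$, and $c\theta=c^{-1}$
because $\cl{\langle x,y\rangle}\le 2$. By Lemma \ref{lm:Kx}, $R(z,u)$ acts as an
automorphism on the abelian group $K_x$, which contains $c$. Hence $e\theta=-e$.
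Modulo $\gamma_4$ we have $e=g(x,y,z,u)$, so
\begin{displaymath}
    \varepsilon=\sigma(xy)-\sigma(x)-\sigma(y)-3e
\end{displaymath}
lies in $\gamma_4$. From $2\varepsilon=0$ we get $6e=0$, and from
$\varepsilon\theta=\varepsilon$ we then get $\sigma(xy)=\sigma(yx)$.

On the other hand, let $S=\langle c,yx,z,u\rangle$. By Lemma \ref{lm:four}(ii),
$\gamma_4(S)$ is generated by $\tau_4(c,yx,z,u)$, which lies in $\gamma_5(Q)=1$. So
Theorem \ref{th:three} applies to $S$. Since $xy=(yx)c$, it gives
\begin{displaymath}
    \sigma(xy)=\sigma(yx)+\sigma(c)+3[[yx,c,z],u].
\end{displaymath}
The last term vanishes, as $c$ lies in the nucleus of $\langle x,y,z\rangle$. Hence
$\tau_4(x,y,z,u)=\sigma(c)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\cl{Q}\le 4$. By Theorem \ref{th:three}(ii) and Lemma \ref{lm:tau4},
\begin{displaymath}
    3\tau_5(x,y,z,u,v)=\tau_4(xy,z,u,v)-\tau_4(x,z,u,v)-\tau_4(y,z,u,v)=0.
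\end{displaymath}
Moreover, $\tau_5$ is antisymmetric in $z$, $u$, and it is symmetric in $u$, $v$ by
Lemma \ref{lm:four}(i). So $2\tau_5=0$ by Lemma \ref{lm:alt}(ii), and $\tau_5=0$.

All $5$-generated subloops now have class at most $3$. Linearity of $g$ in its
first argument is an identity in five variables, so it holds in $Q$. A homomorphism
from $Q$ to the abelian group $\gamma_3$ vanishes on $Q'$, and hence
$\tau_6=g([x_1,x_2,x_3],x_4,x_5,x_6)=0$.

All $6$-generated subloops now have class at most $3$. In the same way, $f$ is
linear in its first argument, and $\tau_7=f([x_1,x_2,x_3],x_4,\dots,x_7)=0$. By
Lemma \ref{lm:four}(ii), $\gamma_4$ is trivial.
\end{proof}

For finite loops, the pairing of Section \ref{sc:three} yields bounds on the order.

\begin{proposition}\label{pr:lower}
Let $Q$ be a finite AIM loop, with $V$, $W$, $Z$ as in Section \ref{sc:three}.
\begin{enumerate}
\item[(i)] If \eqref{eq:aim} fails, then $2^{15}$ or $3^{15}$ divides $|Q|$.
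\item[(ii)] If \eqref{eq:aim} holds and $\cl{Q}=3$, then $8$ divides both $|V|$ and
$|W|$, and $2^7$ divides $|Q|$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use Theorem \ref{th:three} throughout. In case (i), let $F$ be one of $g$, $f$
that is not zero. In case (ii) we have $g=f=0$, and we let $F=s$. In both cases $F$
is linear, alternating and nonzero, say $F(x_1,\dots,x_n)\ne 0$. Since
$\gamma_3(Q)$ has exponent dividing $6$, there are $p\in\{2,3\}$ and a homomorphism
$\chi:\gamma_3(Q)\to\mathbb Z_p$ that does not vanish on this value; $p=2$ in case
(ii). So $p$ divides $|Z|$. The $n$ homomorphisms obtained from $\chi
F(x_1,\dots,x_n)$ by letting one argument vary map $V$ onto $\mathbb Z_p^n$, so
$p^n$ divides $|V|$.

Similarly, $p^r$ divides $|W|$ if some $r\times r$ matrix with entries
$\chi(w_i\mid t_j)$ is invertible. Below, the indices within each symbol are
increasing.

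If $F=s$, pair the three elements $\kappa(x_i,x_j)$ with the three functions
$\kappa_{x_k}$. If $F=f$, pair the ten elements $\alpha(x_i,x_j,x_k)$ with the ten
functions $\alpha_{x_l,x_m}$. In both cases an entry is nonzero exactly when the
two sets of indices are complementary, so the matrix is invertible.

If $F=g$, pair the $6+4$ elements $\kappa(x_i,x_j)$, $\alpha(x_i,x_j,x_k)$ with the
$6+4$ functions $\alpha_{x_l,x_m}$, $\kappa_{x_l}$. The two diagonal blocks consist
of values of $\chi g$ and are invertible as before. The block that pairs $\alpha$
with $\alpha$ is zero, since $f$ vanishes on four elements. So this $10\times 10$
matrix is invertible.

As $|Q|=|V||W||Z|$, we are done.
\end{proof}

\begin{problem}
Let $Q$ be a loop with $\inn Q$ nilpotent of class $k\ge 2$. Is $Q$ nilpotent of
class bounded in terms of $k$?
\end{problem}

\section{Moufang loops of Cs\"org\H{o} type}\label{sc:moufang}

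The Moufang law removes the prime $3$. The following result contains both
\cite[Theorem 4.1]{NaVo} and \cite[Theorem 5.3]{NaVo}.

\begin{theorem}\label{th:moufang}
Let $Q$ be a Moufang AIM loop. Then $\gamma_3(Q)$ has exponent dividing $2$. If $Q$
is finite and $\cl{Q}=3$, then $2^{11}$ divides $|Q|$.
\end{theorem}
\begin{proof}
By Theorem \ref{th:main} and Lemma \ref{lm:Z2}(ii), $Q'$ is an abelian group, and we
write it additively. By \cite[Lemmas 4.2 and 4.3]{NaVo}, which rest on
\cite[Lemma VII.5.5]{Bruck}, a Moufang AIM loop satisfies
\begin{gather}
    [x,y,z]=[y,z,x]=-[y,x,z],\qquad xR(y,z)=x[x,y,z],\label{eq:m1}\\
    [xy,z]=[x,z]+[y,z]+s(x,z,y)+3[x,y,z].\label{eq:m2}
\end{gather}
Moreover, if all commutators of a Moufang loop lie in the nucleus, then every
$R(y,z)$ is an automorphism \cite[Lemma VII.2.2]{Bruck}.

The element $c=[x,y]$ lies in the nucleus of $\langle x,y,z\rangle$. Applying
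\eqref{eq:m2} to $xy=(yx)c$, we get $[xy,z]=[yx,z]+s(x,y,z)$. Applying it to $xy$ and
to $yx$, we get $[xy,z]=[yx,z]+6[x,y,z]$. Hence
\begin{equation}\label{eq:m3}
    s(x,y,z)=6[x,y,z],\qquad 12[x,y,z]=0.
\end{equation}

We claim that $s=0$ implies $\cl{Q}\le 2$. By \eqref{eq:m2} and \eqref{eq:m3},
$x\mapsto 4[x,z]$ is a homomorphism into $Q'$. It vanishes on associators, so $4g=0$.
If $s=0$ then also $3g=0$ by Theorem \ref{th:three}(ii), so $g=0$. Thus commutators
are nuclear, and every $R(y,z)$ is an automorphism. By \eqref{eq:m1} and Lemma
\ref{lm:Z2}(ii), this gives $[xb,y,z]=[x,y,z]+[b,y,z]$ for $b\in Q'$, where the last
term depends on $y$, $z$ only modulo $Q'$. We apply $R(u,v)$ to $[x,y,z]$, expand each
argument, and obtain
\begin{displaymath}
    f(x,y,z,u,v)=f(x,u,v,y,z)+f(y,u,v,z,x)+f(z,u,v,x,y).
\end{displaymath}
The right hand side is $3f(x,y,z,u,v)=0$. So $f=0$, and the claim follows.

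Applying the claim to the quotient of $Q$ by the central subgroup generated by the
values of $s$, we see that these values generate $\gamma_3(Q)$. Hence
$2\gamma_3(Q)=0$.

Let $Q$ be finite of class three, and choose $x$, $y$, $z$ with $s(x,y,z)\ne 0$. We
may assume that $Q=\langle x,y,z\rangle$, so that \eqref{eq:aim} holds. The
associators are then central and the right inner mappings are automorphisms, so the
associator is linear by \eqref{eq:m1}. By \eqref{eq:m3}, the element $3[x,y,z]$ of
$Z$ has order $4$. The homomorphism
\begin{displaymath}
    q\mapsto(3[q,y,z],\,3[x,q,z],\,3[x,y,q])
\end{displaymath}
has image isomorphic to $\mathbb Z_4^3$, so $2^6$ divides $|V|$. Finally, $8$ divides
$|W|$ by Proposition \ref{pr:lower}(ii).
\end{proof}

\section{$2$-loops and $3$-loops of Cs\"org\H{o} type}

We conclude by showing that all these bounds are attained.

Let $p\in\{2,3\}$, and let $\Lambda=\bigoplus\Lambda^i$ be the exterior algebra over
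$\mathbb Z_p$ on generators $e_1,\dots,e_n$. For $u\in\Lambda^1$ write $u=\sum
u_ie_i$. Let $\pi$ be the projection of $\Lambda$ onto
$\Lambda^{p+1}\oplus\Lambda^{p+2}$. We define two mappings $\varphi$, $\lambda$ on
$\Lambda^1\times\Lambda^1$.

For $p=2$, put $v^{(2)}=\sum_{i<j}v_iv_je_ie_j$, so that
$(u+v)^{(2)}=u^{(2)}+v^{(2)}+uv$, and let
\begin{displaymath}
    \varphi(u,v)=\sum_{i<j}u_iv_je_ie_j+uv^{(2)},\qquad \lambda(u,v)=v+v^{(2)}.
\end{displaymath}
For $p=3$, put $\psi(u,v)=\sum_{i<j<k}(u_i-v_i)(u_jv_k-u_kv_j)e_ie_je_k$, which is
symmetric in $u$, $v$, and let
\begin{displaymath}
    \varphi(u,v)=-uv+\psi(u,v),\qquad \lambda(u,v)=v+uv.
\end{displaymath}
The cubic terms are the familiar ones that define code loops and the commutative
Moufang loop of order $81$ and exponent $3$. In both cases
$\varphi(u,0)=\varphi(0,u)=\lambda(u,0)=0$, and
\begin{align}
    \varphi(x,y)+\varphi(x+y,z)-\varphi(y,z)-\varphi(x,y+z)&=xyz,\label{eq:phi}\\
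    \lambda(x,y)+\lambda(x+y,z)-\lambda(x,y+z)&=yz.\label{eq:lambda}
\end{align}
Bilinear terms contribute nothing to \eqref{eq:phi}, and both identities are then
immediate, except for \eqref{eq:phi} with $p=3$. There, with
$d(u,v)=u_jv_k-u_kv_j$, the coefficient of $e_ie_je_k$ on the left is
$x_id(y,z)+2y_id(x,z)+z_id(x,y)$. This is the required determinant, because $2=-1$.

\begin{proposition}\label{pr:construction}
Define multiplication on
\begin{displaymath}
    Q(p,n)=\Lambda^1\times(\Lambda^2\oplus\Lambda^3)\times(\Lambda^{p+1}\oplus\Lambda^{p+2})
\end{displaymath}
by
\begin{displaymath}
    (u,b,r)(v,c,t)=\bigl(u+v,\;b+c+\varphi(u,v),\;r+t+\pi(b\lambda(u,v)+cvu)\bigr).
\end{displaymath}
Then $Q(p,n)$ is an AIM loop. The elements $x_i=(e_i,0,0)$ satisfy
\begin{align*}
    [[x_i,x_j],x_k]&=(0,0,\pi(e_ie_je_k)),\\
    [[x_i,x_j,x_k],x_l]=[[x_i,x_j],x_k,x_l]&=(0,0,e_ie_je_ke_l),\\
    [[x_i,x_j,x_k],x_l,x_m]&=(0,0,\pi(e_ie_je_ke_le_m)).
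\end{align*}
\end{proposition}
\begin{proof}
The element $(0,0,0)$ is neutral, and division can be carried out one coordinate at a
time, so $Q(p,n)$ is a loop. The permutations
\begin{displaymath}
    (x,c,t)\mapsto\bigl(x+y,\;c+A(x),\;t+\pi(cB(x))+C(x)\bigr),
\end{displaymath}
where $y\in\Lambda^1$ and $A$, $B$, $C$ are functions of $x$, form a group. Say that
such a permutation has \emph{type} $(y,A,B)$. Type $(y,A,B)$ followed by type
$(y',A',B')$ gives type
\begin{displaymath}
    (y+y',\;A(x)+A'(x+y),\;B(x)+B'(x+y)).
\end{displaymath}
If $y=y'=0$, the function $C$ of the composition is $C+C'+\pi(AB')$. Hence
permutations of types $(0,A,B)$ and $(0,A',B')$ commute if
\begin{equation}\label{eq:commute}
    \pi(A(x)B'(x))=\pi(A'(x)B(x))\quad\text{for every }x.
\end{equation}

The right and left translations by $(y,b,r)$ have types
$(y,b+\varphi(x,y),\lambda(x,y))$ and $(y,b+\varphi(y,x),xy)$. Let $Y$, $Y'$ be
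elements with first coordinates $y$, $z$. By \eqref{eq:phi}, \eqref{eq:lambda} and
$-zyx=xyz$, both $R(Y,Y')$ and $L(Y,Y')$ have type $(0,xyz,yz)$. The mapping $T(Y)$
has type $(0,\varphi(x,y)-\varphi(y,x),\lambda(x,y)-xy)$, which is
\begin{align*}
    &(0,\;xy+xy^{(2)}+x^{(2)}y,\;y+y^{(2)}+xy)&&\text{if }p=2,\\
    &(0,\;xy,\;y)&&\text{if }p=3.
\end{align*}

We check \eqref{eq:commute} for these generators, naming them by the first
coordinates of their parameters. For two left or right inner mappings with parameters
$y$, $z$ and $u$, $v$, both sides equal $\pi(xyzuv)$. For $T(y)$ and a left or right
inner mapping with parameters $u$, $v$, both sides equal $xyuv$. For $T(y)$ and
$T(z)$, both sides vanish if $p=3$, and they equal
\begin{displaymath}
    xyz+x^{(2)}yz+xy^{(2)}z+xyz^{(2)}
\end{displaymath}
if $p=2$. So the inner mapping group is abelian.

An inner mapping of type $(0,A,B)$ multiplies $(0,c,t)$ by the central element
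$(0,0,\pi(cB(0)))$. We have $B(0)=e_k$ for $T(x_k)$, and $B(0)=e_ke_l$ for
$R(x_k,x_l)$. The elements $[x_i,x_j]$ and $[x_i,x_j,x_k]$ have first coordinate $0$
and second coordinates $e_ie_j$ and $e_ie_je_k$, respectively. The formulas now follow
from \eqref{eq:TR}.
\end{proof}

For $n\ge 4$, both halves of \eqref{eq:aim} thus fail in $Q(p,n)$. The AIM conjecture
fails even for commutative loops. If we take $p=3$, $\varphi=\psi$ and
$\lambda(u,v)=uv$, then \eqref{eq:phi} and \eqref{eq:lambda} still hold and the
multiplication is commutative. For $n=5$, the same proof shows that
$\Lambda^1\times\Lambda^3\times\Lambda^5$ is a commutative AIM loop of order $3^{16}$
with $f\ne 0$.

\begin{theorem}\label{th:orders}
Let $m$ be a positive integer.
\begin{enumerate}
\item[(i)] There is a loop of Cs\"org\H{o} type of order $m$ if and only if $2^7$ or
$3^{15}$ divides $m$.
\item[(ii)] There is an AIM loop of order $m$ that violates \eqref{eq:aim} if and only
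if $2^{15}$ or $3^{15}$ divides $m$.
\item[(iii)] There is a Moufang loop of Cs\"org\H{o} type of order $m$ if and only if
$2^{11}$ divides $m$.
\end{enumerate}
\end{theorem}
\begin{proof}
The conditions are necessary by Theorem \ref{th:main}, Proposition \ref{pr:lower} and
Theorem \ref{th:moufang}. Since we can take direct products with cyclic groups, it
remains to give examples of orders $2^7$, $3^{15}$, $2^{15}$ and $2^{11}$.

The loop of \cite{Csorgo} has order $2^7$; another example is the quotient of $Q(2,3)$
by its central subgroup $0\times\Lambda^3\times 0$. The loop $Q(3,4)$ has order
$3^{4+10+1}$. The quotient of $Q(2,4)$ by its central subgroup $0\times
0\times\Lambda^3$ has order $2^{4+10+1}$. In the last two loops
$[[x_1,x_2,x_3],x_4]\ne 1$, so they are of Cs\"org\H{o} type and violate
\eqref{eq:aim}.

For (iii), let $X$ be the exterior algebra over $\mathbb Z_4$ on $e_1$, $e_2$, $e_3$,
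with homogeneous components $X_i$. By \cite[Section 6]{NaVo}, the multiplication
\begin{displaymath}
    (a,b,c)(a',b',c')=(a+a',\,b+b'+aa',\,c+c'+ba')
\end{displaymath}
makes $X_1\times X_2\times X_3$ a Moufang AIM loop of order $2^{14}$, in which $s$ does
not vanish on the three elements $(e_i,0,0)$. Let a bar denote reduction modulo $2$.
Then $(a,b,c)\mapsto\bar b+\bar a^{(2)}$ is a homomorphism onto $\mathbb Z_2^3$. Its
kernel has order $2^{11}$ and contains the elements $(e_i,0,0)$, so it is of
Cs\"org\H{o} type.
\end{proof}

\begin{corollary}\label{cr:free}
Let $Q$ be the free AIM loop on $n$ generators. Then
\begin{displaymath}
    \gamma_3(Q)\cong\mathbb Z_2^{\binom n3}\times\mathbb Z_6^{\binom n4}\times\mathbb Z_3^{\binom n5}.
\end{displaymath}
In particular, the exponent $6$ in Theorem \ref{th:main} cannot be lowered.
\end{corollary}
\begin{proof}
By Theorems \ref{th:three} and \ref{th:main}, $\gamma_3(Q)$ is a quotient of the group
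on the right. For $p=2$ and $p=3$, the loop $Q$ maps onto the subloop $\langle
x_1,\dots,x_n\rangle$ of $Q(p,n)$, and by Proposition \ref{pr:construction} the image of
$\gamma_3(Q)$ contains $0\times 0\times(\Lambda^{p+1}\oplus\Lambda^{p+2})$. So
$|\gamma_3(Q)|$ is divisible by $2^{\binom n3+\binom n4}3^{\binom n4+\binom n5}$, which
is the order of the group on the right.
\end{proof}

\end{document}
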